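\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=(\alph*)}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\uRep}{\operatorname{\underline{Rep}}}
\newcommand{\defn}[1]{\emph{#1}}
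\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Tensor categories below the Delannoy category]{Classification of semi-simple tensor categories \\ growing more slowly than the Delannoy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the semi-simple pre-Tannakian categories in characteristic~0 generated by an object $X$ with $\dim \End(X^{\otimes n})=o(n)^{2n}$. They are built from Deligne's categories $\uRep(\GL_t)$ and $\uRep(\bO_t)$ by finitely many products, wreath products with $\fS_t$, and extensions by supergroups. The bound is sharp, since the Delannoy category has growth $O(n)^{2n}$ and is not of this form. The main step is to construct simple commutative algebras from the growth hypothesis alone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Deligne \cite{Deligne1}, a pre-Tannakian category in characteristic~0 in which tensor powers grow at most exponentially is the representation category of a supergroup. There are two main sources of examples with faster growth. One is interpolation, which produces $\uRep(\GL_t)$, $\uRep(\bO_t)$, $\uRep(\fS_t)$ and their relatives \cite{Deligne2, Knop, Mori}. The other is the theory of measures on oligomorphic groups \cite{repst}, which also produces categories that interpolation cannot reach. The basic example of these is the Delannoy category \cite{line}.

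The difference matters in practice. Questions about algebras in an interpolation category can often be transferred to ordinary groups, whereas Etingof and Snowden \cite{ES} needed special arguments to classify the simple commutative algebras in the Delannoy category. Such algebras are also what connects an abstract category to a permutation group. Harman and Snowden \cite{discrete} proved that a category generated by an \'etale algebra comes from an oligomorphic group, and suggested that oligomorphic groups and their algebraic analogs explain all pre-Tannakian categories in characteristic~0. Their theorem takes the algebra as given. In this paper we construct the algebras from a bound on growth, and use them to classify the semi-simple categories that grow more slowly than the Delannoy category.

\subsection{Statement of results}

Fix an algebraically closed field $k$ of characteristic~0, and let $\fT$ be a semi-simple pre-Tannakian category. We adjoin an odd line to all of our categories, and write $\Gamma(Y)$ for the super vector space of invariants of $Y$; see \S \ref{ss:tencat}. Put $\psi_X(n)=\dim \End(X^{\otimes n})$. We say that $X$ is \defn{slow} if
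\begin{displaymath}
\lim_{n \to \infty} \psi_X(n)^{1/2n}/n=0.
\end{displaymath}
This holds, for example, if the length of $X^{\otimes n}$ is $o(c^n n!)$ for every $c>0$.

The classification uses two constructions. The \defn{core} $\fT^{\flat}$ is obtained from $\fT$ by trivializing the objects of moderate growth (\S \ref{s:core}). A supergroup acts on its $\Hom$ spaces, and the invariants are the $\Hom$ spaces of $\fT$.

The \defn{wreath product} $\fG \wr \fS_t$ of a category $\fG$ is defined for $t \in k$ \cite{Mori}. If $\fG$ is the representation category of a group $H$, it interpolates those of the groups $H \wr \fS_n$. It is the additive Karoubian tensor category generated by objects $[N]$, for $N \in \fG$, with $[N]^{\vee}=[N^{\vee}]$ and
\begin{equation} \label{eq:wreath}
\Gamma([N_1] \otimes \cdots \otimes [N_m]) = \bigoplus_{\pi} \bigotimes_{B \in \pi} \Gamma\Big( \bigotimes_{i \in B} N_i \Big),
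\end{equation}
where $\pi$ runs over the partitions of the set $\{1, \ldots, m\}$. Contractions are computed in $\fG$, merging the blocks involved, and a block that is completely contracted contributes a factor of $t$. If $\fG$ is trivial we get $\uRep(\fS_t)$.

\begin{definition} \label{defn:con}
We define \defn{constructible} generators recursively. A generator $X$ of $\fT$ is constructible if the following conditions hold:
\begin{enumerate}
\item $\fT^{\flat}$ is a finite Deligne product of categories $\uRep(\GL_s)$ and $\uRep(\bO_s)$, with parameters outside $\bZ$, and of categories $\fG_a \wr \fS_{t_a}$, with $t_a \notin \bN$.
\item The image of $X$ in $\fT^{\flat}$ is a summand of $L \oplus \bigoplus_a [N_a]$. Here $N_a$ is a constructible generator of $\fG_a$, and $L$ is a sum of copies of $\bone$, of the standard objects of the factors $\uRep(\GL_s)$ and $\uRep(\bO_s)$, and of their duals, up to parity.
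\end{enumerate}
The recursion is finite, and begins with the case where there are no wreath products.
\end{definition}

The following is our main result.

\begin{maintheorem} \label{mainthm}
A generator of a semi-simple pre-Tannakian category is slow if and only if it is constructible.
\end{maintheorem}

As a consequence, we obtain an analog of Deligne's fiber functor.

\begin{maintheorem} \label{mainthm2}
A semi-simple pre-Tannakian category with a slow generator admits a tensor functor to a category built from $\sVec$ and the categories $\uRep(\GL_s)$ and $\uRep(\bO_s)$, with $s \notin \bZ$, by finitely many Deligne products and wreath products with $\fS_t$, with $t \notin \bN$.
\end{maintheorem}

The targets here interpolate representation categories of ordinary groups, such as the groups $((\GL_a \wr \fS_b) \times \bO_c) \wr \fS_d$. The proofs rest on a result that needs no growth hypothesis. Call $\fT$ \defn{pure} if its objects of moderate growth are all trivial.

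\begin{maintheorem} \label{mainthm3}
In a pure semi-simple pre-Tannakian category, the invariant tensors are freely generated under tensor product (see \S \ref{ss:mono} for the precise statement).
\end{maintheorem}

\begin{remark}
The bound in Theorem~\ref{mainthm} cannot be relaxed from $o(n)$ to $O(n)$. For the generator $X=\mathcal{C}(\mathbf{R})$ of the Delannoy category, $\psi_X(n)$ is the ordered Bell number of index $2n$, so $\psi_X(n)^{1/2n}=O(n)$ \cite{fast}. This category is pure \cite[\S 2.3]{SS} and has no non-trivial self-dual simple object \cite{line}. Every factor allowed in Definition~\ref{defn:con} has such an object, so the Delannoy category has no constructible generator.
\end{remark}

\begin{remark}
Theorem~\ref{mainthm} has a counterpart for permutation groups, where slow growth is related to monadic stability and to iterated wreath products of symmetric groups \cite{Bodor, Braunfeld}. We do not use those results. Our proof uses semi-simplicity throughout, and we make no claim about the non-semi-simple case.
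\end{remark}

\subsection{Sketch of proof}

We first pass to the core, which is pure. In \S \ref{s:free} we prove Theorem~\ref{mainthm3}, so that every invariant tensor is uniquely a polynomial in indecomposable ones. Three ideas there are borrowed. We adjoin vectors to objects as in \cite{Deligne1}, obtaining something like the Nullstellensatzian categories of \cite{BHR}. Lemma~\ref{lem:indep} is a multilinear version of the polynomiality theorem of Erman, Sam, and Snowden \cite{ESS}. The device of differentiating an equation of minimal degree is taken from Draisma \cite{Draisma}.

The growth hypothesis enters in \S \ref{s:prim}. If we glue two tensors with $n$ free slots to a fixed tensor, their slots can be interleaved in $\binom{2n}{n}$ ways. Were the results always independent, iteration would give factorial growth. Slow growth therefore forces relations. From these we obtain a class of simple objects, called primitive, through which indecomposable tensors factor. In $\fG \wr \fS_t$ they are the non-trivial constituents of the objects $[N]$.

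In \S \ref{s:alg} we compare the ways of factoring tensors with four and five slots. This produces a primitive object $U$ such that $\bone \oplus U$ is a simple \'etale algebra. (Passing from small tensors to an algebra is also the method of the recognition theorem in \cite{SS}.) In \S \ref{s:proof} we show that these algebras exhibit the core as a product of classical factors and wreath products, and conclude by induction.

\subsection{Tensor category terminology} \label{ss:tencat}

Tensor categories and tensor functors are $k$-linear and symmetric. \defn{Pre-Tannakian} means abelian and rigid, with objects of finite length, finite dimensional $\Hom$ spaces, and $\End(\bone)=k$. Ours are all semi-simple, so simple objects have non-zero dimension. An object has \defn{moderate growth} if the lengths of its tensor powers grow at most exponentially. Equivalently, it is \defn{Schur-finite}, that is, killed by some Schur functor \cite{Deligne1}.

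Each category comes with an odd line $\Pi$, which belongs to every subcategory we consider. This is arranged by replacing $\fT$ with $\fT \boxtimes \sVec$, which does not affect $\psi_X$. Deligne products and wreath products are formed over $\sVec$. We put $\Gamma(Y)=\Hom(\bone, Y) \oplus \Hom(\Pi, Y)$, and call an object \defn{trivial} if it is a sum of copies of $\bone$ and $\Pi$. A simple object $L$ is never isomorphic to $\Pi L$ or $\Pi L^{\vee}$, as one sees from dimensions. We list simple objects up to parity. Subspaces are graded, chosen elements are homogeneous, and Koszul signs are suppressed.

A commutative algebra $E$ is \defn{\'etale} if its trace form is perfect. A simple commutative algebra is \'etale if and only if its dimension is non-zero \cite[\S 2.3]{ES}. In that case every $E$-module is a summand of a free one, and the $E$-modules form a semi-simple pre-Tannakian category.

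\subsection{Notation}

The following notation is used throughout:
\begin{description}[align=right,labelwidth=2cm,leftmargin=!]
\item[ $\fT^{\flat}$ ] the core of $\fT$
\item[ $X_S$ ] the tensor product of a family $(X_i)_{i \in S}$; we write $X^n$ for a constant family
\item[ $\overline{X}_S$ ] the quotient of $X_S$ by the ideal generated by invariants (\S \ref{ss:mono})
\item[ $Q$ ] invariant tensors modulo decomposable ones (\S \ref{ss:mono})
\item[ $\circ$ ] gluing of tensors (\S \ref{ss:glue})
\end{description}

\section{The core} \label{s:core}

In this section we define the core, and see what slow growth says about it.

\subsection{Construction}

Let $\fT_{\md} \subset \fT$ be the tensor subcategory of Schur-finite objects, and let $Y_{\md}$ be the largest summand of $Y$ in it. By Deligne's theorem there is a tensor functor $\varphi \colon \fT_{\md} \to \sVec$, unique up to isomorphism. It identifies $\fT_{\md}$ with the category of representations of an affine supergroup scheme $G$ on which a given element of order at most two acts by parity. (See \cite{Deligne1}, and \cite[\S 6]{Coulembier} for categories that are not finitely generated.)

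Put $\Gamma'(Y)=\varphi(Y_{\md})$. Its space of $G$-invariants is $\Hom(\bone, Y)$. Form the category with the same objects as $\fT$ in which the maps $Y \to Z$ are the even elements of $\Gamma'(Y^{\vee} \otimes Z)$. Its Karoubi envelope is the \defn{core} $\fT^{\flat}$; this is the usual de-equivariantization. There is a faithful tensor functor $F \colon \fT \to \fT^{\flat}$ with $\Gamma(FY)=\Gamma'(Y)$, and it sends Schur-finite objects to trivial ones. The group $G(k)$ acts on $\fT^{\flat}$ by tensor automorphisms fixing the objects $FY$.

\begin{lemma} \label{lem:blocks}
Let $G$ act on a finite dimensional superalgebra $R$. A central idempotent fixed by $G(k)$ is $G$-invariant. In particular, if $R^G=k$ then $G(k)$ permutes the blocks of $R$ transitively.
\end{lemma}

\begin{proof}
The Lie superalgebra of $G$ acts by derivations, and these kill central idempotents.
\end{proof}

\begin{proposition} \label{prop:core}
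The core is a pure semi-simple pre-Tannakian category.
\end{proposition}

\begin{proof}
The spaces $\Gamma'(Y)$ and $\Gamma'(Y^{\vee})$ are dual, so the trace pairings on the $\Hom$ spaces of $\fT^{\flat}$ are perfect. Let $Y$ be simple in $\fT$, let $R=\Gamma'(Y^{\vee} \otimes Y)$, let $\tau$ be the trace on $R$, and let $c \in R \otimes R$ be dual to the form $\tau(xy)$. As $c$ is $G$-invariant, it is an endomorphism of $Y \otimes Y$ in $\fT$. Its trace is $\tau(1)=\dim Y \ne 0$, so it is not nilpotent.

Write $R=\prod R_i$ as a product of blocks, and $c=\sum c_i$ with $c_i \in R_i \otimes R_i$. By Lemma~\ref{lem:blocks}, no $c_i$ is nilpotent. We have $c_i (x \otimes y)=(y \otimes x) c_i$, so $c_i^2$ lies in the center of $R_i \otimes R_i$, which is local. Hence $c_i$ is invertible. Every ideal $I$ of $R_i$ therefore satisfies $I \otimes R_i=R_i \otimes I$, and so $R_i$ is simple.

Thus $\End(FY)$, the even part of $R$, is semi-simple, and every object of $\fT^{\flat}$ is a finite sum of objects with endomorphism ring $k$. A non-zero map between two of these is invertible, because the trace pairing is perfect. So $\fT^{\flat}$ is semi-simple. Finally, $G(k)$ permutes the isotypic components of $FY$ transitively. If one of them is Schur-finite then $Y$ is Schur-finite, and $FY$ is trivial.
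\end{proof}

\subsection{Growth in the core}

We do not know at the outset that $F$ preserves slow objects. The following weaker statement will suffice.

\begin{proposition} \label{prop:transfer}
Let $X_0 \in \fT$ be slow, and let $X=F(X_0 \oplus X_0^{\vee})$, with its natural self-duality. Then the following holds.
\begin{enumerate}
\item[$(\ast)$] Let $\Sigma$ be a finite set of invariants in tensor powers of $X$. The elements of $\Gamma(X^{\otimes n})$ made from at most $2n$ members of $\Sigma$ (counted with repetition) by products, contractions, and permutations span a space of dimension $o(n)^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Y=X_0 \oplus X_0^{\vee}$. The object $Y^{\otimes n}$ is a sum of $2^n$ objects whose endomorphism rings have dimension $\psi_{X_0}(n)$, so
\begin{equation} \label{eq:dual}
\psi_Y(n) \le 4^n \psi_{X_0}(n).
\end{equation}
Let $M$ be the sum of $\bone$ and the moderate parts of the powers of $Y$ in which the members of $\Sigma$ lie, and let $w=\dim_k \varphi(M)$. The invariants in question lie in $\varphi(M_n)$, where $M_n$ is the sum of the images of all maps $M^{\otimes 2n} \to Y^{\otimes n}$ in $\fT$. The simple constituents of $M_n$ occur in $M^{\otimes 2n}$. The Cauchy--Schwarz inequality thus gives $\dim_k \varphi(M_n) \le w^{2n} \psi_Y(n)^{1/2}$.
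\end{proof}

\section{Theorem~\ref*{mainthm3}} \label{s:free}

Throughout this section, $\fT$ is pure.

\subsection{Monomials} \label{ss:mono}

Let $(X_i)_{i \in I}$ be a finite family of objects. An element of $\Gamma(X_I)$ is a \defn{tensor}, and the elements of $I$ are its \defn{slots}. A tensor is \defn{decomposable} if it lies in the sum of the products $\Gamma(X_B) \cdot \Gamma(X_{I \setminus B})$ over non-empty proper subsets $B \subset I$, and \defn{indecomposable} otherwise. Let $Q(X_I)$ be the quotient of $\Gamma(X_I)$ by the decomposable tensors. It depends on the family, and we write, for instance, $Q(A,B,Y_S)$ when the family consists of $A$, $B$, and the $Y_s$. We use the same notation for $\Gamma$.

For each non-empty $B \subset I$, choose elements of $\Gamma(X_B)$ lifting a basis of $Q(X_B)$, and call them \defn{variables}. A \defn{monomial} is a product of variables whose sets of slots, called its \defn{blocks}, partition $I$. The monomials clearly span $\Gamma(X_I)$. Here is the precise form of Theorem~\ref{mainthm3}.

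\begin{theorem} \label{thm:free}
The monomials form a basis of $\Gamma(X_I)$.
\end{theorem}

For $S \subset I$, let $J_S \subset X_S$ be the sum of the subobjects $\Gamma(X_B) \otimes X_{S \setminus B}$ over non-empty $B \subset S$, and put $\overline{X}_S=X_S/J_S$. If $S \ne \emptyset$ then $\overline{X}_S$ has no trivial summand. Since $\Gamma$ is exact, $\Gamma(J_S \otimes X_{I \setminus S})$ is spanned by the monomials with a block contained in $S$.

\subsection{Vectors}

For a commutative algebra $\Lambda$ in $\operatorname{Ind} \fT$, put $\omega(Y)=\Gamma(\Lambda \otimes Y)$. This is an exact functor, and there are products $\omega(Y) \otimes \omega(Z) \to \omega(Y \otimes Z)$. If $\Lambda$ is simple then $K=\omega(\bone)$ is a field. (An odd invariant generates a nilpotent ideal, and so vanishes.)

\begin{proposition} \label{prop:vectors}
There is a simple $\Lambda$ such that every non-zero element of every $\omega(Y \otimes Z)$ has non-zero contraction with some element of $\omega(Y^{\vee})$.
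\end{proposition}

\begin{proof}
Maps of simple algebras are injective, and filtered unions of simple algebras are simple. By transfinite iteration, it is thus enough to treat one non-zero $u \in \Gamma(\Lambda \otimes Y \otimes Z)$ by enlarging a given simple $\Lambda$. We may assume that $u$ is even. Regard $u$ as an invariant of
\begin{displaymath}
\Lambda_+=\Lambda \otimes \operatorname{Sym}(Y \oplus Z) \quad \text{and of} \quad \Lambda_-=\Lambda \otimes \operatorname{Sym}(\Pi Y \oplus \Pi Z).
\end{displaymath}
If it is not nilpotent in $\Lambda_{\pm}$ then $1-u$ is not a unit there, because of the grading. Take a simple quotient of $\Lambda_{\pm}/(1-u)$. Over it, the contraction of $u$ with the tautological vectors of $Y^{\vee}$ and $Z^{\vee}$ is non-zero, as required.

Suppose that $u^n=0$ in both algebras. The element $u^{\otimes N}$ of $\omega(Y^{\otimes N} \otimes Z^{\otimes N})$ is invariant under the diagonal action of $\fS_N$. Its annihilator in $k[\fS_N]$, acting on $Y^{\otimes N}$, is therefore a two-sided ideal. For $N \ge n$ this ideal contains the symmetrizer and the anti-symmetrizer of $\fS_n$, so for $N \ge n^2$ it is the unit ideal. But $u$ defines a non-zero map of $\Lambda$-modules $\Lambda \otimes (Y \otimes Z)^{\vee} \to \Lambda$. This map is surjective, and hence so are its tensor powers. Thus $u^{\otimes N} \ne 0$, a contradiction.
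\end{proof}

Fix such a $\Lambda$. A non-zero map out of $Y_1 \otimes \cdots \otimes Y_n$, even with coefficients in $\Lambda$, is then non-zero on some product of vectors $y_i \in \omega(Y_i)$. In particular, if $\omega(Y)$ is finite dimensional over $K$ then $Y$ is Schur-finite, and hence trivial. Define decomposable elements, variables, and monomials for $\omega$, over $K$, just as for $\Gamma$.

\begin{lemma} \label{lem:indep}
The $\omega$-monomials form a basis of $\omega(X_I)$.
\end{lemma}

\begin{proof}
We use induction on $\# I$. Given a non-trivial relation, let $B$ be a block of largest size in it. Write the relation as $\sum z h_z+h=0$, where $z$ runs over the variables for $B$ and no monomial of $h$ has $B$ as a block. Contract every slot outside $B$ with a vector of the dual object. Since $B$ meets at least two blocks of each monomial of $h$, the contraction of $h$ is decomposable. The contraction of each $h_z$ is a scalar, which must therefore vanish. Thus $h_z=0$ for all $z$, contradicting the inductive hypothesis.
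\end{proof}

\subsection{Descent}

The next proposition shows that the variables for $\Gamma$ can be included among those for $\omega$. Theorem~\ref{thm:free} then follows from Lemma~\ref{lem:indep}.

\begin{proposition} \label{prop:descent}
If $f \in K \otimes \Gamma(X_I)$ is decomposable in $\omega(X_I)$ then it is a $K$-linear combination of decomposable tensors.
\end{proposition}

\begin{proof}
Extending scalars does not change the simple objects of $\fT$, and we will not use algebraic closedness, so assume $K=k$. We may assume that $f$ is even and non-zero, so that $m=\# I \ge 2$. If some $X_i$ is trivial then every tensor is decomposable, so assume that each $\omega(X_i)$ is infinite dimensional. Call the $\omega$-variables occurring in $f$ \defn{old} and the others \defn{new}. Let $s$ be the number of old variables.

\textit{Step 1: an equation for $f$.} The slots of $X_I^{\otimes r}$ form the set $I \times \{1, \ldots, r\}$. For a set of slots that maps bijectively to some $B \subset I$, we use copies of the variables for $B$. The group $\fS_r^I$ permutes the monomials in these copies, up to sign. There are at most $r!^m/\prod r_j!$ monomials consisting of $r_j$ copies of the $j$th old variable, for $1 \le j \le s$. Every monomial of $f^{\otimes r}$ has at least $2r$ factors. Its translates under $\fS_r^I$ therefore span a space of dimension at most
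\begin{displaymath}
r!^m \sum_{R \ge 2r} s^R/R!,
\end{displaymath}
which is less than $r!^{m-1}$ for large $r$. So there is a non-zero $a \in k[\fS_r^I]$, right invariant under the diagonal $\fS_r$, with $a f^{\otimes r}=0$. Take $r$ minimal.

\textit{Step 2: its derivative.} Define a map $\theta \colon X_I \to X_I^{\otimes r}$ in $\fT$ by $\theta(y)=a(f^{\otimes (r-1)} \otimes y)$. We claim that $\theta \ne 0$. Write $a=\sum_{\sigma} \sigma a_{\sigma}$, where $\sigma$ runs over coset representatives for $\fS_{r-1}^I$ and $a_{\sigma} \in k[\fS_{r-1}^I]$. Each $a_{\sigma}$ is right invariant under the diagonal $\fS_{r-1}$, so some $a_{\sigma} f^{\otimes (r-1)}$ is non-zero by minimality. Let $y$ be a product of new variables $y_i \in \omega(X_i)$. The positions of the $y_i$ in a monomial of $\theta(y)$ determine $\sigma$, and so $\theta(y) \ne 0$.

Let $H_S \subset X_S$ be the kernel of the map $X_S \to X_{I \setminus S}^{\vee} \otimes X_I^{\otimes r}$ adjoint to $\theta$. Thus $H_{\emptyset}=0$, and $h \in \omega(H_S)$ if and only if $\theta(hy)=0$ for all $y \in \omega(X_{I \setminus S})$. It is enough to test this on products of vectors.

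Let $z$ be a variable for $B$, and let $z' \in \omega(X_B)$. By Lemma~\ref{lem:indep}, there is a derivation $D=z' \partial_z$ of the span of the monomials above that replaces each copy of $z$ by a copy of $z'$. It commutes with $\fS_r^I$. Applying it to $af^{\otimes r}=0$ gives $\theta(z' \partial_z f)=0$. Hence
\begin{equation} \label{eq:partial}
\partial_z f \in \omega(H_{I \setminus B}).
\end{equation}
If $z$ is new then $Df=0$, so $D$ commutes with $\theta$. Applying $D$ to $\theta(hy)=0$, we see that $\partial_z$ maps $\omega(H_S)$ into $\omega(H_{S \setminus B})$ whenever $z$ is new and $B \subset S$.

\textit{Step 3: we have $H_S \subset J_S$.} We use induction on $S$, and may assume $S \ne \emptyset$. Let $\epsilon=\sum z \partial_z$, the sum being over the new variables with slots in $S$. This is a diagonalizable operator on $\omega(X_S)$ with finite dimensional kernel. By Step~2 and induction, it maps $\omega(H_S)$ into $\omega(H_S) \cap \omega(J_S)$. The image $Y$ of $H_S$ in $\overline{X}_S$ thus has $\omega(Y)$ finite dimensional. So $Y$ is trivial, and therefore zero.

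\textit{Step 4: conclusion.} Fix $i \in I$. We have $f=\sum z \partial_z f$, summed over the variables having $i$ as a slot. By \eqref{eq:partial} and Step~3, $f$ lies in $\omega(X_i \otimes J_{I \setminus \{i\}})$. It therefore lies in $\Gamma(X_i \otimes J_{I \setminus \{i\}})$, and so is decomposable.
\end{proof}

We record two consequences of Theorem~\ref{thm:free}. First, if every monomial of a tensor has at least $b$ blocks, then its $b$-block part is a well-defined element of $\bigoplus_{\pi} \bigotimes_{B \in \pi} Q(X_B)$. Second, $\Gamma(X_I)$ and $\Gamma(X_I^{\vee})$ have the same dimension, so induction on $I$ gives
\begin{equation} \label{eq:Qdual}
\dim_k Q(X_I)=\dim_k Q(X_I^{\vee}).
\end{equation}

\section{Primitive objects} \label{s:prim}

From here through \S \ref{ss:structure}, $\fT$ is pure and is generated by an object $X=X' \oplus (X')^{\vee}$ satisfying condition $(\ast)$ of Proposition~\ref{prop:transfer}. Fix a decomposition of $X'$ into simple objects, and the dual decomposition of $(X')^{\vee}$. We call the non-trivial summands \defn{sorts}. A tensor whose slots are sorts is also regarded as a tensor in a power of $X$.

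\subsection{Gluing} \label{ss:glue}

Let $P$ be a non-trivial simple object. If $t$ has a slot $P^{\vee}$ and $s$ has a slot $P$, we write $t \circ s$ for their contraction along these slots, and call this \defn{gluing}. Gluing induces a map on the spaces $Q$. Given disjoint non-empty sets of slots $Z$ and $S$, a monomial on $Z \sqcup S$ is \defn{crossing} if each of its blocks meets both. The crossing monomials give a basis of
\begin{equation} \label{eq:cross}
\Gamma(\overline{A}_Z \otimes \overline{Y}_S)=\bigoplus_P Q(A_Z, P^{\vee}) \otimes Q(P, Y_S),
\end{equation}
where $P$ runs over the non-trivial simple objects. This equality holds by semi-simplicity, since $Q(P,Y_S)=\Gamma(P \otimes \overline{Y}_S)$.

The following lemma is our only use of $(\ast)$.

\begin{lemma} \label{lem:double}
Let $(L_z)_{z \in Z}$ be a family of at least two sorts, and let $g_1, \ldots, g_p$ be indecomposable tensors, with $g_j \in \Gamma(L_Z, X^{a_j})$ and $a_j \ge 1$. Given subspaces $V_z \subset Q(L_z^{\vee}, X^n)$ of a common dimension $d>0$, and $z \ne z'$, glue elements of $V_z$ and $V_{z'}$ to $g_j$ at $z$ and $z'$, interleaving the new slots in all $\binom{2n}{n}$ ways. Let $r_j(z,z')$ be the dimension of the span of the results in $Q$. Then for every $c>0$ one can choose $n \ge 1$ and the $V_z$ so that $r_j(z,z')<c \binom{2n}{n} d^2$ for all $j$, $z$, and $z'$.
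\end{lemma}

\begin{proof}
Suppose that this fails for some $c$. Call a subspace $V \subset Q(X^N)$ \defn{marked} if there are distinct slots, indexed by $Z$, in which all of its elements take values in the summands $L_z^{\vee}$. By \eqref{eq:Qdual} applied to the slots of $g_1$, there is a marked line $V^0 \subset Q(X^{N_0})$ with $N_0 \ge 3$.

Let $V^i \subset Q(X^{N_i})$ be marked, of dimension $d_i$. It defines subspaces $V_z$ with $n=N_i-1$, and for some $j$, $z$, $z'$ we have $r_j(z,z') \ge c \binom{2n}{n} d_i^2$. Each interleaving yields a marked subspace, since the mark used up at $z$ is still present in the tensor glued at $z'$. There are at most $(2n)^{\# Z}$ possible positions for the marks. Choosing the best one, we get a marked subspace $V^{i+1} \subset Q(X^{N_{i+1}})$ with
\begin{displaymath}
N_{i+1}=2N_i+\# Z+a_j-4, \qquad \frac{d_{i+1}}{N_{i+1}!} \ge N_i^{-C} \Big( \frac{d_i}{N_i!} \Big)^2,
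\end{displaymath}
where $C$ is independent of $i$. We have $N_i \ge 2^i$ and $N_i=O(2^i)$. It follows that $2^{-i} \log(d_i/N_i!)$ is bounded below, and so $d_i \ge \epsilon^{N_i} N_i!$ for some $\epsilon>0$. But $V^i$ is spanned by the classes of tensors made from fewer than $2^{i+1} \le 2N_i$ members of a fixed finite set. This contradicts $(\ast)$.
\end{proof}

We also need to know that gluing cannot degenerate at every slot.

\begin{lemma} \label{lem:leaf}
Let $g \in \Gamma(L_Z, Y_S)$ be indecomposable, with the $L_z$ sorts and with $Z$ and $S$ non-empty. There is a slot $z \in Z$ such that, for every indecomposable $\alpha \in \Gamma(L_z^{\vee}, X^W)$, the tensor $g \circ \alpha$ contains a monomial each of whose blocks meets both $W$ and $S$.
\end{lemma}

We call such a slot a \defn{leaf} of $g$.

\begin{proof}
Suppose that each $z$ has a counterexample $\alpha_z$, with new slots $W_z$. Glue all of them to $g$, and discard the monomials with a block inside some $W_z$. Each remaining monomial defines a graph on $Z \sqcup S$: regard the slots in $W_z$ as belonging to the vertex $z$, and join two vertices if some block meets both. Some monomial $\mu$ has a connected graph. Otherwise, applying left inverses of the injections $\alpha_z \colon L_z \to \overline{X^{W_z}}$ would show that $g$ is decomposable.

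Choose $z \in Z$ at maximal distance from $S$ in this graph. Every other vertex is then joined to $S$ by a path avoiding $z$. The monomial $\mu$ arises from some monomial $\mu'$ of $g \circ \alpha_z$ on gluing the other tensors, and gluing can only subdivide blocks. A block of $\mu'$ that misses $W_z$ would disconnect the graph. A block of $\mu'$ that misses $S$ contains no element of $Z \setminus \{z\}$, by the choice of $z$. It would thus be a block of $\mu$ inside $W_z$. So $\mu'$ has no block of either kind, contrary to the choice of $\alpha_z$.
\end{proof}

\subsection{Primitive objects}

A non-trivial simple object $P$ is \defn{primitive} if there is an $s \in \Gamma(P, X^a)$, for some $a$, such that $t \mapsto t \circ s$ is injective on $Q(X^n, P^{\vee})$ for all $n \ge 1$. Sorts are primitive: take $a=1$.

Every non-trivial simple object occurs in a power of $X$. Taking the least such power, we see that it is a slot of an indecomposable tensor whose other slots are sorts.

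\begin{proposition} \label{prop:glue}
Duals of primitive objects are primitive. If $(A_z)_{z \in Z}$ and $(Y_s)_{s \in S}$ are non-empty families, with the $A_z$ primitive, then gluing gives an injection
\begin{equation} \label{eq:glue}
\bigoplus_{P \ \mathrm{primitive}} Q(A_Z, P^{\vee}) \otimes Q(P, Y_S) \to Q(A_Z, Y_S).
\end{equation}
\end{proposition}

\begin{proof}
First let the $A_z=L_z$ be sorts. Suppose that a non-zero element $\sum_j t_j \otimes s_j$ of the source has $f=\sum_j t_j \circ s_j$ decomposable. Here $t_j \in \Gamma(L_Z, P_j^{\vee})$ is indecomposable. Let $s'_j$ witness the primitivity of $P_j$, and put $g_j=t_j \circ s'_j$. We will show that the $g_j$ violate Lemma~\ref{lem:double}.

By \eqref{eq:cross}, $f$ contains a crossing monomial. Let $b \ge 2$ be the least number of blocks in such a monomial, and let $B_1, \ldots, B_b$ be a partition that occurs. Let subspaces $V_z$ of dimension $d$ be given. Choose $z_i \in B_i \cap Z$; the choice of $z_1$ and $z_2$ is specified below. Glue $\alpha \in V_{z_1}$ and $\beta \in V_{z_2}$ to $f$, with new slots $W_1$ and $W_2$. Put $W_i=\{z_i\}$ for $i \ge 3$, and $W=\bigcup W_i$. Let $\rho$ be the projection discarding all monomials with a block that misses $W$ or misses $S$.

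A monomial of $f$ contributes to $\rho(f \circ (\alpha, \beta))$ only if each of its blocks meets $S$ and contains some $z_i$. By minimality of $b$, each block then contains exactly one $z_i$. Hence each block of a surviving monomial meets exactly one $W_i$, and the monomial determines the partition from which it came.

We bound the rank of $\alpha \otimes \beta \mapsto \rho(f \circ (\alpha, \beta))$ from below, for a fixed interleaving. By the above, we may replace $f$ by its component in $\bigotimes Q(B_i)$. Applying suitable functionals to the factors with $i \ge 3$, we get a non-zero element of $Q(B_1) \otimes Q(B_2)$. It defines an isomorphism $C_1^* \to C_2$ for certain subspaces $C_i \subset Q(B_i)$, of dimension $D$, say.

Let $z_1$ be a leaf of some non-zero $c \in C_1$, so that $\rho(c \circ V_{z_1})$ has dimension $d$. We can then choose $\alpha_1, \ldots, \alpha_r \in V_{z_1}$ successively, with $r \ge d/D$, so that $\rho(C_1 \circ \alpha_i)$ is not contained in the sum of the previous such spaces. Choose a functional $\xi_i$ that kills the previous spaces but not this one. It gives a non-zero element of $C_1^*$, and so a non-zero $c_i \in C_2$. Let $z_2$ be a common leaf of at least $r/\# Z$ of the $c_i$. With respect to the $\alpha_i$ and $\xi_i$, our map is block triangular with diagonal entries $\beta \mapsto \rho(c_i \circ \beta)$. Its rank is therefore at least $d^2/(D \cdot \# Z)$.

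Now vary the interleaving. A surviving monomial has at most $\# S$ blocks, and $W_1$ is the intersection of $W$ with a union of them. So it occurs for at most $2^{\# S}$ interleavings. Counting leading monomials, we find that the total rank is at least $\binom{2n}{n} d^2/(2^{\# S} D \cdot \# Z)$.

Let $u$ be a linear combination of interleaved pairs $(\alpha, \beta)$. If every $g_j \circ u$ is decomposable then so is every $t_j \circ u$. Each monomial of $f \circ u$ then has a block missing $S$, so $\rho(f \circ u)=0$. Thus $\sum_j r_j(z_1,z_2)$ is at least the total rank just estimated. This contradicts Lemma~\ref{lem:double}.

We have proved that \eqref{eq:glue} is injective when the $A_z$ are sorts. In particular, if $P$ is primitive then $t \circ s$ is indecomposable for all indecomposable $t \in \Gamma(X^n, P^{\vee})$ and $s \in \Gamma(P, X^a)$. So $P^{\vee}$ is primitive. For general $A_z$, glue to each slot $z \in Z$ an indecomposable tensor whose other slots are sorts. By the case just treated, this operation is injective on both sides of \eqref{eq:glue}, and it reduces us to that case.
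\end{proof}

\subsection{Probes}

Let $A_1$, $A_2$, and $(A_w)_{w \in W}$ be primitive, and fix $w_0 \in W$. A \defn{probe} for $(A_1,A_2)$ is a non-zero element
\begin{displaymath}
u \in \bigoplus_{W=W_1 \sqcup W_2,\ w_0 \in W_1} Q(A_1^{\vee}, A_{W_1}) \otimes Q(A_2^{\vee}, A_{W_2}).
\end{displaymath}
Using variables as representatives, we regard $u$ as a tensor. It defines a map $\overline{u} \colon A_1 \otimes A_2 \to \overline{A}_W$. If $g$ has slots $1$ and $2$ carrying $A_1$ and $A_2$, we write $g \circ u$ for the contraction along both. We will often use the following fact.
\begin{enumerate}
\item[$(\dagger)$] If $g$ is a non-zero combination of $b$-block monomials in which $1$ and $2$ lie in different blocks, then the $b$-block part of $g \circ u$ is non-zero.
\end{enumerate}
To see this, fix a splitting $(W_1,W_2)$ that occurs in $u$, and consider the monomials whose blocks cut $W$ in this way. The reversed splitting does not occur, because of $w_0$. So the claim follows by applying Proposition~\ref{prop:glue} to the two blocks involved.

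\begin{lemma} \label{lem:probe}
If $g$ is indecomposable with at least three slots, all primitive, then there is a probe $u$ for the slots $1$ and $2$ such that $g \circ u$ is decomposable.
\end{lemma}

\begin{proof}
Glue to each slot $i$ of $g$ an indecomposable tensor $t_i$ whose other slots are sorts. The result $g'$ is indecomposable. By \eqref{eq:Qdual} and Proposition~\ref{prop:glue}, we can arrange that $t_1$ has at least two new slots $w_0$ and $z_1$. Let $z_2$ be a new slot of $t_2$. Lemma~\ref{lem:double}, with $Z=\{z_1,z_2\}$, gives a non-zero combination $u'$ of interleaved pairs such that $g' \circ u'$ is decomposable. Let $u$ be obtained by gluing $u'$ to $t_1$ and $t_2$. By Proposition~\ref{prop:glue}, $u$ is non-zero and $g \circ u$ is decomposable.
\end{proof}

\begin{lemma} \label{lem:kernel}
If $u$ is a probe then every non-trivial simple summand $P$ of $\ker(\overline{u})$ is primitive.
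\end{lemma}

\begin{proof}
Let $s \in \Gamma(P^{\vee},A_1,A_2)$ be the inclusion, and let $t \in \Gamma(X^Z,P)$ be indecomposable. The tensor $t \circ s$ has non-zero crossing part by \eqref{eq:cross}. If it is decomposable, this part is a combination of two-block monomials separating $1$ and $2$. By $(\dagger)$, $(t \circ s) \circ u$ then has non-zero crossing part, contrary to $P \subset \ker(\overline{u})$. So $t \circ s$ is always indecomposable. Gluing to the slots $1$ and $2$ of $s$ indecomposable tensors whose other slots are sorts, we find that $P^{\vee}$ is primitive.
\end{proof}

\subsection{Factorization}

Let $g \in \Gamma(A_1,A_2,A_S)$ have primitive slots, with $S \ne \emptyset$. We say that $g$ \defn{factors} if its class lies in the image of \eqref{eq:glue}, with $Z=\{1,2\}$. An \defn{extension} of $g$ is the result of finitely many steps of the following kind: choose two slots $i$ and $j$ other than $1$ and $2$, and glue on a non-zero element of some $Q(A_i^{\vee},A_{W'_1}) \otimes Q(A_j^{\vee},A_{W'_2})$ with primitive slots. Each step is injective on $Q$, by Proposition~\ref{prop:glue}.

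\begin{proposition} \label{prop:factor}
Let $g$ as above be indecomposable.
\begin{enumerate}
\item Some extension of $g$ factors.
\item If $g$ has four slots then $g$ factors.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a probe $u$, with slots $W$, such that $g \circ u$ is decomposable. Let $h$ be the crossing part of $g \circ u$ with respect to $W$ and $S$. If $h=0$ then the map $\overline{A}_S^{\vee} \to A_1 \otimes A_2$ defined by $g$ lands in $\ker(\overline{u})$, and so $g$ factors by Lemma~\ref{lem:kernel}.

Suppose $h \ne 0$. Let $b \ge 2$ be the least number of blocks in a monomial of $h$, and let $i,j \in S$ lie in different blocks of such a monomial. Choose a probe $e$ for $i$ and $j$, with slots $W'$, such that $g \circ e$ is decomposable. Put $S'=(S \setminus \{i,j\}) \sqcup W'$, and work modulo monomials with a block inside $W$ or inside $S'$. Then $g \circ e \equiv a$, where $a$ is a combination of two-block monomials separating $1$ and $2$. Gluing on $u$ and $e$ in either order gives
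\begin{equation} \label{eq:twosided}
h \circ e \equiv a \circ u.
\end{equation}
The $b$-block monomials on the left in which $W'$ meets two blocks come only from the $b$-block monomials of $h$ that separate $i$ and $j$. By $(\dagger)$, the left side thus has non-zero $b$-block part, and no monomial with fewer blocks. In particular $a \ne 0$, and applying $(\dagger)$ to the right side gives $b=2$.

Let $e_0$ be a non-zero component of $e$, belonging to a splitting $(W'_1,W'_2)$. Let $a_0$ be the part of $a$ whose blocks cut $W'$ into $W'_1$ and $W'_2$. Let $h_0$ be the sum of the two-block terms of $h$ that separate $i$ and $j$. By \eqref{eq:twosided},
\begin{equation} \label{eq:component}
h_0 \circ e_0 \quad \text{and} \quad a_0 \circ u \quad \text{have the same two-block part.}
\end{equation}

(a) The tensor $g'=g \circ e_0-a_0$ has the class of an extension of $g$, and $g' \circ u$ is decomposable. By \eqref{eq:component}, the crossing two-block monomials of $g' \circ u$ all come from two-block monomials of $h$ that do not separate $i$ and $j$. So they involve fewer partitions than those of $h$ do. Repeating the argument with $g'$ and the same $u$, we eventually remove all two-block monomials from $h$. By the above we then have $h=0$.

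(b) Here $S=\{i,j\}$ and $h=h_0$. By Proposition~\ref{prop:glue}, we can regard \eqref{eq:component} as an equality in the direct sum, over primitive $P$ and $P'$, of the spaces
\begin{displaymath}
\Big( \bigoplus_{W=W_1 \sqcup W_2} Q(A_{W_1},P) \otimes Q(A_{W_2},P') \Big) \otimes \Big( Q(P^{\vee},A_{W'_1}) \otimes Q((P')^{\vee},A_{W'_2}) \Big).
\end{displaymath}
One side is $h \otimes e_0$. The other is a sum of two terms, whose first factors are $u$ and $u$ with its slots $1$ and $2$ exchanged. Apply a functional to the second factor that takes the value $1$ on $e_0$. We find $h=\mu \circ u$, where $\mu$ lies in the sum of $\Gamma(A_1,A_i) \cdot \Gamma(A_2,A_j)$ and $\Gamma(A_1,A_j) \cdot \Gamma(A_2,A_i)$. Thus $g-\mu$ factors by the first paragraph, and hence so does $g$.
\end{proof}

\section{Construction of \'etale algebras} \label{s:alg}

In this section, all slots are primitive unless we say otherwise. Every block then has at least two slots, so $\Gamma=Q$ for tensors with two or three slots.

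\subsection{Tensors with four slots}

Let $g \in Q(A_1,A_2,A_3,A_4)$, and let $ij|kl$ be one of the three ways to divide the slots into pairs. By Propositions~\ref{prop:glue} and~\ref{prop:factor}, $g$ has a unique representative
\begin{displaymath}
g_{ij|kl} \in \bigoplus_{P \ \mathrm{primitive}} \Gamma(A_i,A_j,P^{\vee}) \circ \Gamma(P,A_k,A_l).
\end{displaymath}
We call the elements of this space \defn{trees} of shape $ij|kl$. Two representatives of $g$ differ by a sum of products of tensors with two slots.

\begin{lemma} \label{lem:pentagon}
We have the following:
\begin{enumerate}
\item There are unique $\lambda_{ij|kl}(g) \in \Gamma(A_i,A_j) \otimes \Gamma(A_k,A_l)$ such that $g_{ij|kl}+\lambda_{ij|kl}(g)$ is the same for all three shapes.
\item For a tree, write $\lambda$ for the term in (a) belonging to its shape. Let $f \in \Gamma(A_4,A_5,P^{\vee})$ and $h \in Q(P,A_1,A_2,A_3)$, and write $h_{P3|12}=\sum q \circ \alpha$ and $h_{P1|23}=\sum q' \circ \alpha'$, where $q$ and $q'$ carry the slot $P$. Then
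\begin{displaymath}
\sum \lambda(f \circ q) \circ \alpha=\sum \lambda(f \circ q') \circ \alpha'.
\end{displaymath}
\end{enumerate}
\end{lemma}

\begin{proof}
Index five slots by $\bZ/5$. There are five planar trivalent trees with these leaves, each determined by two disjoint pairs of the form $\{i,i+1\}$. By the four-slot case and Proposition~\ref{prop:glue}, the tensors glued according to any one of these trees map isomorphically onto the same subspace of $Q$. An element of this subspace thus has five representatives.

The two representatives that share the pair $\{i,i+1\}$ differ by monomials with two blocks, of sizes two and three, where the smaller block is disjoint from $\{i,i+1\}$. Taken in cyclic order, the five differences sum to zero.

The block $\{3,5\}$ can occur only in the difference for $\{1,2\}$, so it does not occur there. Apply this to $\alpha \circ g$, where $g \in Q(P,A_3,A_4,A_5)$ and $\alpha \in \Gamma(A_1,A_2,P^{\vee})$ are non-zero. Given $g$, such an $\alpha$ exists by \eqref{eq:Qdual}. We find that the difference of two of the three trees representing $g$ has no component of the third shape. This is equivalent to (a).

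The block $\{4,5\}$ can occur only in the differences for $\{1,2\}$ and $\{2,3\}$. For the class of $f \circ h$, its contributions to these are the two sides of (b), with opposite signs.
\end{proof}

\subsection{Units}

An \defn{insertion} for a primitive object $P$ is a family of even maps
\begin{displaymath}
\iota \colon \Gamma(P,A,B) \to \Gamma(A,B),
\end{displaymath}
natural in $A$ and $B$ and compatible with their exchange, that has the following property. For $h \in Q(P,A_1,A_2,A_3)$, applying $\iota$ to the factor carrying $P$ gives the same element $\iota(h) \in \Gamma(A_1,A_2,A_3)$ for each of the three trees representing $h$. One should think of $\iota$ as putting the identity of an algebra in the slot $P$. We call $P$ a \defn{unit} if $P$ or $\Pi P$ has a non-zero insertion. We say that a unit $P$ \defn{acts} on $A$ if $\Gamma(P,A,A^{\vee}) \ne 0$.

The space $\Gamma(A_4,A_5)$ has dimension at most one. So Lemma~\ref{lem:pentagon}(b) says that $\iota_f(q)=\lambda(f \circ q)$ is an insertion, up to parity.

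\begin{lemma} \label{lem:unit}
Let $\iota$ be a non-zero insertion for $P$.
\begin{enumerate}
\item There is an $m \in \Gamma(P,P,P^{\vee})$ that is sent to $\id_P$ by applying $\iota$ in either slot $P$. Every insertion for $P$ is a multiple of $\iota$.
\item The map $\iota$ is injective on each $\Gamma(P,A,B)$. Thus this space vanishes unless $B=A^{\vee}$, up to parity, and $P$ acts on $A$. If $P$ acts on $A$, there is a unique $b_A$ with $\iota(b_A)=\id_A$.
\item Let $g$ be indecomposable with at least three slots, and suppose $P$ acts on the object $A_1$ in its first slot. Then $P$ acts on the object $A_2$ in its second slot, and $b_{A_1} \circ g=b_{A_2} \circ g$ in $Q$, where the gluings are at these two slots.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\iota'$ be another insertion, and use subscripts to distinguish two slots $P$. On $Q(P,P,A,B)$, we can apply $\iota$ in the first slot and $\iota'$ in the second, in either order. The results agree, as one sees by using trees in which these slots lie in different factors. Evaluating on $m \circ q$, with $m \in \Gamma(P,P,P^{\vee})$ and $q \in \Gamma(P,A,B)$, gives
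\begin{displaymath}
\iota_1(m) \cdot \iota'(q)=\iota'_2(m) \cdot \iota(q),
\end{displaymath}
where $\iota_1(m)$ and $\iota'_2(m)$ are regarded as scalars. Taking $\iota'=\iota$ shows that $\iota_1(m)=\iota_2(m)$. Since $\iota \ne 0$, there is some $q \in \Gamma(P,A,A^{\vee})$ with $\iota(q)=\id_A$. Applying $\iota$ twice to $q \circ q$ gives $\id_A$. Rewriting $q \circ q$ as a tree in which the two slots $P$ are paired, we find an $m$ with $\iota_1(m) \ne 0$. The displayed equation now shows that $\iota'$ is a multiple of $\iota$.

(b) By the proof of (a), we have $\iota_1=\iota_2$ on $Q(P,P,A,B)$. Let $q \in \Gamma(P,A,B)$ be non-zero. Then $\iota_2(m \circ q)=q$. Rewrite $m \circ q$ as a tree in which the second slot $P$ is paired with $B$. We see that there is some $b \in \Gamma(P,B^{\vee},B)$ with $\iota(b)=\id_B$. Hence
\begin{displaymath}
q=\iota_2(q \circ b)=\iota_1(q \circ b)=\iota(q) \circ b,
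\end{displaymath}
and so $\iota(q) \ne 0$.

(c) By (b), $\iota$ is also injective on $Q(P,A_1,A_2,A_3)$. Suppose $g$ has three slots. Then $\iota(b_{A_1} \circ g)=g \ne 0$. Using the tree that pairs $P$ with $A_2$, we see that $P$ acts on $A_2$. As $\iota(b_{A_2} \circ g)=g$ too, the equality follows. The statement therefore holds whenever $g$ factors. It holds in general by Proposition~\ref{prop:factor}(a), since extension is injective on $Q$ and commutes with gluing at the slots $1$ and $2$.
\end{proof}

By (b) and (c), at most one unit acts on a given primitive object. Indeed, if $P$ and $P'$ act on $A$ then $P$ acts on $P'$. So $\Gamma(P',P,(P')^{\vee}) \ne 0$, which forces $P=P'$ up to parity.

Call a primitive object \defn{classical} if it is not a slot of any indecomposable tensor with three or more slots.

\begin{lemma} \label{lem:exist}
If $A$ is primitive and not classical then a unit $U$ acts on $A$. It is self-dual, and has a non-zero insertion of the form $\iota_f$.
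\end{lemma}

\begin{proof}
By Proposition~\ref{prop:factor}(a), there is a non-zero $s \in \Gamma(A,B,C)$. Choose $s' \in \Gamma(A^{\vee},B^{\vee},C^{\vee})$ whose complete contraction with $s$ is non-zero, and let $g$ be the class of $s \circ s'$, glued along $C$. Contract $A$ with $A^{\vee}$ and $B$ with $B^{\vee}$ in the identity
\begin{displaymath}
s \circ s'+\lambda_{AB|A^{\vee}B^{\vee}}(g)=g_{AA^{\vee}|BB^{\vee}}+\lambda_{AA^{\vee}|BB^{\vee}}(g).
\end{displaymath}
The first tree gives a non-zero scalar. The second gives zero, since primitive objects have no invariants. So one of the two terms $\lambda$ is non-zero. There is thus a tree $f \circ q$ with $\lambda(f \circ q) \ne 0$, where $q \in \Gamma(U,A,A')$ for some $U$ and $A'$. The insertions $\iota_f$ and $\iota_q$ show that $U$ and $U^{\vee}$ are units, and $U$ acts on $A$. Finally, $\Gamma(U^{\vee},U,U) \ne 0$ by Lemma~\ref{lem:unit}(a). Applying Lemma~\ref{lem:unit}(b) to $U^{\vee}$ shows that $U$ is self-dual.
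\end{proof}

\subsection{The algebra}

Fix $U$ as in Lemma~\ref{lem:exist}, with its parity chosen so that $\iota=\iota_f$ is even. The space $\Gamma(U,U,U)$ is one-dimensional. It is fixed by a transposition, by Lemma~\ref{lem:unit}(a), and hence by $\fS_3$. Applying $\iota$ to a generator $m$ gives a symmetric self-duality $\langle\,,\rangle$ of $U$. With this identification, $m$ is a commutative product $uv$ on $U$, and $b_A$ is a map $U \otimes A \to A$, which we write as $b(u)a$.

The insertion $\iota_m$ equals $c \iota$ for a scalar $c$. We have $c \ne 0$, since $\iota_f(m) \ne 0$ means that $\lambda(f \circ m) \ne 0$. Suppose $U$ acts on $A$. The trees $b_A \circ b_A$ and $m \circ b_A$ have the same image under $\iota$, and thus the same class. Lemma~\ref{lem:pentagon}(a) now gives
\begin{equation} \label{eq:assoc}
\begin{aligned}
b(u)b(v)a &= b(uv)a+c \langle u,v \rangle a && \text{if $A \ne U$ (up to parity),} \\
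u(vw)+c \langle v,w \rangle u &= (uv)w+c \langle u,v \rangle w.
\end{aligned}
\end{equation}
In each equation, the terms other than the first are linearly independent, by Theorem~\ref{thm:free} and Proposition~\ref{prop:glue}.

Put $E=\bone \oplus U$, with unit $\bone$ and product $u \cdot v=uv+c \langle u,v \rangle$. By \eqref{eq:assoc}, $E$ is a commutative associative algebra, and every $A \ne U$ on which $U$ acts is an $E$-module. We call these modules, together with $E$ and $\Pi E$, the \defn{basic} $E$-modules.

\begin{proposition} \label{prop:etale}
We have the following:
\begin{enumerate}
\item $E$ is a simple \'etale algebra, and $t=\dim E$ is not $0$ or $1$.
\item An $E$-module whose simple constituents in $\fT$ are all trivial or primitive is a sum of basic modules.
\item Sums of basic modules are closed under $\otimes_E$ and duality.
\end{enumerate}
\end{proposition}

\begin{proof}
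(a) The algebra is simple because $c \ne 0$, and $t \ne 1$ because $\dim U \ne 0$. The space $Q(U,U,U,U)$ is one-dimensional, so $\End(U \otimes U)$ has dimension four and $\End(\operatorname{Sym}^2 U)$ has dimension three. Hence $\operatorname{Sym}^2 U=\bone \oplus U \oplus L$ with $L$ simple. We have $\dim L=t(t-3)/2$. So $t \ne 0$, and $E$ is \'etale.

(b) Let $N$ be a simple such module. If it has a trivial constituent then it is $E$ or $\Pi E$. Otherwise, Lemma~\ref{lem:unit}(b) shows that its isotypic components are submodules, so $N=A \otimes V$ for a primitive $A$ and a super vector space $V$. Since $c \ne 0$, the action of $U$ is non-zero, and it has the form $b_A \otimes p$ with $p \in \End(V)$. Comparing the associative law for $N$ with \eqref{eq:assoc}, we find that $p^2=1$, that $p^2=p$, and that $A \ne U$. Thus $p=1$, and $N$ is basic.

(c) The dual of a module $N$ has underlying object $N^{\vee}$, so (b) applies to it. Let $A$ and $A'$ be basic modules other than $E$ and $\Pi E$. Then $A \otimes_E A'$ is a summand of $A \otimes A'$ on which the two actions of $U$ agree. It is thus killed by the probe $b_A \otimes \id_{A'}-\id_A \otimes b_{A'}$. Now apply Lemma~\ref{lem:kernel} and (b).
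\end{proof}

\section{Theorems~\ref*{mainthm} and~\ref*{mainthm2}} \label{s:proof}

In this section we determine the structure of the pure category $\fT$, and then prove the two theorems by induction.

\subsection{Recognizing wreath products}

Let $E$ be as above, and let $\fG$ be a tensor subcategory of the category of sums of basic modules. Let $\delta \in \Gamma(E \otimes E)$ be the separability idempotent. For $N_1, \ldots, N_m \in \fG$, write $\delta_{ij}$ for its action on the slots $i$ and $j$ of $N_1 \otimes \cdots \otimes N_m$. The common image of the $\delta_{ij}$ is $N_1 \otimes_E \cdots \otimes_E N_m$, and we call its invariants \defn{diagonal}. Taking products of diagonal invariants gives a map
\begin{equation} \label{eq:partition}
\bigoplus_{\pi} \bigotimes_{B \in \pi} \Gamma(N_B^E) \to \Gamma(N_1 \otimes \cdots \otimes N_m),
\end{equation}
where $N_B^E$ is the tensor product over $E$ of the $N_i$ with $i \in B$. We identify the dual of a module with its dual in $\fT$ using the trace of $E$. Contraction of diagonal invariants is then computed in $\fG$, with a factor of $t$ for a complete contraction. So \eqref{eq:partition} defines a tensor functor $\fG \wr \fS_t \to \fT$ sending $[N]$ to $N$.

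\begin{proposition} \label{prop:wreath}
This functor is fully faithful, and $t \notin \bN$.
\end{proposition}

\begin{proof}
We show that \eqref{eq:partition} is bijective. The idempotent $\omega_r=\prod_{i<j} (1-\delta_{ij})$ of $E^{\otimes r}$ is non-zero, as otherwise $\bigwedge^r E=0$. Given a non-zero element of the source, choose a finest partition $\pi$ occurring in it. Apply the idempotent that uses $\delta_{ij}$ within blocks of $\pi$ and $1-\delta_{ij}$ between them. This kills the other terms. It does not kill the term for $\pi$, since $\Gamma(N^E_B) \otimes E$ is a summand of $N^E_B$ and $\omega_r \ne 0$. So the map is injective.

We prove surjectivity by induction on $m$. We may assume that the $N_i$ are basic, and need only treat $g \in \Gamma(A_1, \ldots, A_m)$, where $A_i$ is the non-trivial summand of $N_i$. There is nothing to prove if $m=1$. If $m=2$ then $g$ is a multiple of a coevaluation. This is diagonal if $A_1 \ne U$, and is a combination of $\delta$ and $1 \otimes 1$ if $A_1=U$.

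Let $m \ge 3$, and write $\equiv$ for congruence modulo the image of \eqref{eq:partition}. Add a slot $0$ carrying $E$, and put
\begin{displaymath}
h=(\delta_{01}-\delta_{02})(1 \otimes g).
\end{displaymath}
Let $\mu$ multiply slot $0$ into slot $1$. Then $\mu(h)=g-\delta_{12} g \equiv g$, since $\delta_{12} g$ is an invariant of a product of $m-1$ objects of $\fG$.

Now decompose $h$, using $E=\bone \oplus U$ in each of the slots $0$, $1$, $2$ that carries $E$. The component with no trivial slot is decomposable, by Lemma~\ref{lem:unit}(c). Its blocks have between $2$ and $m-1$ slots, so its image under $\mu$ is $\equiv 0$ by induction. The other components are found by taking traces. The trace of $h$ in slot $0$ vanishes. If $N_1=E$, the trace in slot $1$ is $g$, with slot $1$ renamed $0$; this component contributes $t^{-1} g$ to $\mu(h)$. If $N_2=E$, the trace in slot $2$ is $-g$, with slot $2$ renamed $0$; this component contributes the product of the unit in slot $2$ and a tensor with $m-1$ slots. Thus $g \equiv 0$ or $g \equiv t^{-1} g$. As $t \ne 1$, we have $g \equiv 0$ in either case.

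It follows that the \'etale algebra $\omega_r E^{\otimes r}$ has a one-dimensional space of invariants, and so is simple. Its dimension $t(t-1) \cdots (t-r+1)$ is therefore non-zero for all $r$.
\end{proof}

\subsection{The structure of the core} \label{ss:structure}

Recall that $X=X' \oplus (X')^{\vee}$. Let $U_1, \ldots, U_p$ be the units that act on sorts, with algebras $E_a$ of dimensions $t_a$. Let $X_a$ be the sum of the simple summands of $X'$, other than copies of $U_a$ and $\Pi U_a$, on which $U_a$ acts. Let $\fG_a$ be the tensor category of $E_a$-modules generated by $X_a$.

\begin{theorem} \label{thm:key}
The category $\fT$ is the Deligne product of the categories $\fG_a \wr \fS_{t_a}$ and of finitely many categories $\uRep(\GL_s)$ and $\uRep(\bO_s)$ with $s \notin \bZ$. The classical sorts are the standard objects of the latter factors and their duals, up to parity.
\end{theorem}

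\begin{proof}
Divide the sorts and the primitive constituents of the objects of the $\fG_a$ into classes, up to parity. There is one class for each $a$, consisting of the objects on which $U_a$ acts, and one class $\{L,L^{\vee}\}$ for each classical sort $L$. By Lemmas~\ref{lem:unit} and~\ref{lem:exist}, the slots of an indecomposable tensor all lie in one class. By Theorem~\ref{thm:free}, the functor to $\fT$ from the Deligne product of the categories generated by the classes is fully faithful. It is essentially surjective because the sorts generate $\fT$.

The factors for the units are given by Proposition~\ref{prop:wreath}. For a classical sort $L$, the invariants in tensor products of $L$ and $L^{\vee}$ have a basis given by matchings. So $L$ generates $\uRep(\GL_s)$ if it is not self-dual. Otherwise, one of $L$ and $\Pi L$ is symmetrically self-dual, and generates $\uRep(\bO_s)$. These categories are semi-simple only if $s \notin \bZ$ \cite{Deligne2}.
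\end{proof}

\subsection{Completion of proof}

We now return to an arbitrary $\fT$ with a slow generator $X_0$. By Propositions~\ref{prop:core} and~\ref{prop:transfer}, Theorem~\ref{thm:key} applies to $\fT^{\flat}$, with $X'=FX_0$. In order to use induction, we must realize the $\fG_a$ in terms of $\fT$, where we control growth.

\begin{lemma} \label{lem:induct}
Suppose $X_a \ne 0$. There is a semi-simple pre-Tannakian category $\fH$ with a slow generator $N$ such that:
\begin{enumerate}
\item The length of $N \otimes N^{\vee}$ in $\fH$ is less than that of $X_0 \otimes X_0^{\vee}$ in $\fT$.
\item There is an equivalence $\fH^{\flat} \cong \fG_a^{\flat}$ matching the images of $N$ and $X_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G(k)$ fixes $X$, and so permutes the primitive objects and the units. The object $\bigoplus_b X_b$ is thus a $G(k)$-stable sum of isotypic components of $FX_0$. By Lemma~\ref{lem:blocks}, it equals $FY$ for a summand $Y$ of $X_0$.

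By Theorem~\ref{thm:key} and \eqref{eq:wreath}, the sum of the trivial and primitive summands of $FY \otimes FY^{\vee}$ is the subalgebra $\bigoplus_b X_b \otimes_{E_b} X_b^{\vee}$. By Lemma~\ref{lem:blocks} again, it comes from a subalgebra of $Y \otimes Y^{\vee}$. The functor $F$ takes the center of this subalgebra to the product of the $E_b$ with $X_b \ne 0$. So the center is \'etale. Let $E$ be its simple factor such that $E_a$ is a factor of $FE$. Put $N=EY$, and let $\fH$ be the tensor category of $E$-modules generated by $N$.

The $n$th tensor power of $N$ over $E$ is a summand of $X_0^{\otimes n}$, so $N$ is slow. The object $N \otimes_E N^{\vee}$ is the centralizer of $E$ in the algebra $N \otimes N^{\vee}$. It is a proper summand, since that algebra has center $\bone$. This proves (a).

Consider the tensor functor $\Phi \colon \fH \to \fG_a$ given by $\Phi(M)=E_a \cdot FM$. It sends $N$ to $X_a$. Let $M \in \fH$ be simple. By Lemma~\ref{lem:blocks}, $G(k)$ permutes the isotypic components of the $FE$-module $FM$ transitively. So if $\Phi(M)$ has a non-zero Schur-finite summand then $M$ is Schur-finite in $\fH$. It follows that $\Phi(M)_{\md}=\Phi(M_{\md})$ for all $M$. Use $\Phi$ to pull back the fiber functor of $(\fG_a)_{\md}$. The induced functor on cores is then fully faithful, and it is essentially surjective because $X_a$ generates.
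\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Suppose $X_0$ is slow. We use induction on the length of $X_0 \otimes X_0^{\vee}$. By Lemma~\ref{lem:induct}, each non-zero $X_a$ is a constructible generator of $\fG_a$; if $X_a=0$ then $\fG_a$ is $\sVec$. Let $N_a$ be the sum of $X_a$ and sufficiently many copies of $E_a \oplus \Pi E_a$. This is again constructible. Theorem~\ref{thm:key} now shows that $X_0$ is constructible.

Conversely, suppose $X_0$ is constructible, and use the notation of Definition~\ref{defn:con}. For an object $Y$, put $\gamma_Y(z)=\sum_n \dim_k \Gamma(Y^{\otimes n}) z^n/n!$. By induction on the depth of the recursion, each $N_a$ is slow. By \eqref{eq:dual}, the series $\gamma_a$ associated to $N_a \oplus N_a^{\vee}$ is entire. Let $Y$ be the sum of $L \oplus \bigoplus [N_a]$ and its dual. By \eqref{eq:wreath} and the exponential formula,
\begin{displaymath}
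\gamma_Y=\exp \Big( q+\sum_a (\gamma_a-1) \Big),
\end{displaymath}
where $q$ is a polynomial of degree at most two. So $\gamma_Y$ is entire. As $\psi_{X_0}(n) \le \dim_k \Gamma(Y^{\otimes 2n})$, the object $X_0$ is slow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
By Theorem~\ref{mainthm} and induction on the depth of the recursion, each $\fG_a$ has a functor of the required kind. Wreath products are functorial, so $\fT^{\flat}$ has one too. Compose it with $F$.
\end{proof}

\end{document}
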